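\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\tcf}{tcf}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\rk}{rk}
\newcommand{\rest}{\mathbin{\upharpoonright}}

\title{The Baumgartner--Hajnal relation at $\aleph_{\omega+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
From GCH and a huge cardinal we force a model of GCH in which $\aleph_{\omega+1}\rightarrow(\alpha)^2_m$ for every ordinal $\alpha<\aleph_{\omega+1}$ and every finite $m$.
Thus the first singular case of a problem of Erd\H{o}s and Hajnal consistently has a positive answer.
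The relation is proved by a pcf argument under $2^{\aleph_\omega}=\aleph_{\omega+4}$, and it survives the collapse of $2^{\aleph_\omega}$.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{ordinal partition relation} $\lambda\rightarrow(\alpha)^2_m$ means that every coloring $c:[\lambda]^2\rightarrow m$ has a homogeneous set of order type $\alpha$.
In Problem 10 of \cite{EH}, Erd\H{o}s and Hajnal asked whether, under GCH, $\mu^+\rightarrow(\alpha)^2_2$ holds for an infinite cardinal $\mu$ and all $\alpha<\mu^+$.
We show that a positive answer is consistent at the first singular cardinal.

\begin{theorem}\label{thmmain}
Assume GCH, and suppose that there is a huge cardinal.
Then some generic extension satisfies GCH and $\aleph_{\omega+1}\rightarrow(\alpha)^2_m$ for every $\alpha<\aleph_{\omega+1}$ and every finite $m$.
\end{theorem}

Neither the order type nor the number of colors can be increased.
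This is a consistency result, and we do not decide whether GCH alone implies the relation.

Erd\H{o}s and Rado \cite{ER} proved that $\mu^+\rightarrow(\mu+1)^2_m$ whenever $2^{<\mu}=\mu$.
Baumgartner and Hajnal \cite{BH} obtained every $\alpha<\mu^+$ for $\mu=\aleph_0$.
For a regular uncountable $\mu=2^{<\mu}$, Baumgartner, Hajnal and Todor\v{c}evi\'c \cite{BHT} reached $\mu+\xi$ whenever $2^{|\xi|}<\mu$.
For a measurable $\mu$, Foreman and Hajnal \cite{FH} reached all the ordinals below a large ordinal $\Omega(\mu)$.
These improvements concern regular cardinals.
At a singular $\mu$ we know of no earlier result beyond $\mu+1$, even a consistency result.

More is known about polarized relations at a strong limit singular $\mu$.
Building on Shelah \cite{Sh586}, Garti and Villaveces \cite{GV} study monochromatic products whose large side has an arbitrary order type below $\mu^+$.
Their main idea is to bound $\mu^+$ functions at once in a product of true cofinality above $\mu^+$.
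The bound translates each row of the coloring into one of fewer than $\mu$ patterns.
Garti and Shelah \cite{GS} applied such bounds in three consecutive products, and proved the consistency of $\binom{\mu^+}{\mu}\rightarrow\binom{\mu^+}{\mu}_2$ at $\mu=\aleph_\omega$.

We use this translation, in the threefold form of \cite{GS}, as one step of an induction on the order type of the \emph{small} side.
The outcome is $\binom{\mu^+}{\alpha}\rightarrow\binom{\mu^+}{\alpha}_m$ for every indecomposable $\alpha<\mu^+$.
A polarized relation of this kind, obtained from Martin's axiom, is also the starting point of \cite{BH}.
The difficulty is that the number of patterns grows during the induction, and it must not reach $\mu$.
We reduce it after each step by an argument with Galvin--Hajnal ranks.
This is related in purpose to the decompositions of ordinals used in \cite{FH}.

Section 2 isolates the assumption that we need, called a gauge, and forces it at $\aleph_\omega$.
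Section 3 derives the partition relations from a gauge.
It can be read directly after Definition \ref{defgauge}.

Throughout, $m$ is a positive integer, and ``almost all $n$'' means all but finitely many.
An ordinal is indecomposable if it is an ordinal power of $\omega$.
If a set of indecomposable type is divided into finitely many parts, then one part has the same type.
The natural sum of ordinals, which is strictly increasing in each summand, is denoted by $\oplus$.
A forcing notion is $\theta$-closed if decreasing sequences of length less than $\theta$ have lower bounds.
For partition calculus see \cite{HL}, for iterated forcing see \cite{Cu}, and for Prikry type forcing see \cite{Gi}.

\section{Gauges}

Let $F$ be a countably complete proper filter on a set $Z$.
The \emph{Galvin--Hajnal rank} \cite{GH} of an ordinal valued function $f$ on $Z$ is
\[
\|f\|_F=\sup\{\|g\|_F+1: g<_F f\}.
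\]
It is monotone in $f$ and in $F$, and it is positive iff $f$ is positive almost everywhere.
We identify an ordinal $\gamma$ with the constant function, so $\|\gamma\|_F\geq\gamma$.
For an $F$-positive set $A$, let $F+A$ be the filter generated by $F$ and $A$.
We shall use the following standard fact, see \cite[Section 1]{Sh938}:
\begin{enumerate}
\item[$(*)$] If $\bigcup_{k<\omega}Z_k\in F$ then $\|f\|_F=\|f\|_{F+Z_k}$ for some $F$-positive $Z_k$.
\end{enumerate}

Suppose that $\langle\kappa_n:n<\omega\rangle$ is an increasing sequence of infinite cardinals.
For an infinite cardinal $\sigma\leq\kappa_n$, let $F_{\sigma,n}$ be the filter on $[\kappa_n^{++}]^{\leq\sigma}$ generated by the cones $\{z:z_0\subseteq z\}$.
It is $\sigma^+$-complete.
We write $\|\gamma\|_{\sigma,n}$ for the rank of $\gamma$ with respect to this filter.

\begin{definition}[Gauge]\label{defgauge}
Assume that $\mu>\cf(\mu)=\omega$ and GCH holds below $\mu$.
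A \emph{gauge} on $\mu$ consists of an increasing sequence $\langle\kappa_n:n<\omega\rangle$ of infinite cardinals with limit $\mu$, and an infinite cardinal $\sigma(\rho)<\mu$ for each $\rho<\mu^+$, such that:
\begin{enumerate}
\item[$(\aleph)$] For $i=2,3,4$, every family of $\mu^+$ functions in $\prod_n\kappa_n^{+i}$ is bounded modulo finite sets.
\item[$(\beth)$] If $\rho<\mu^+$ then $\|\rho\|_{\sigma(\rho),n}=\rho$ for almost all $n$.
\item[$(\gimel)$] If $\gamma<\rho<\mu^+$ then for almost all $n$ there is $\beta<\rho$ such that $\|\gamma\|_{\sigma(\rho),n}\leq\beta$ and $\sigma(\beta)\leq\kappa_n^{+3}$.
\end{enumerate}
\end{definition}

Requirement $(\beth)$ is an instance of a conjecture of Shelah on ranks, \cite[Conjecture 0.1]{Sh938}.
We shall obtain it, together with $(\gimel)$, from ultrafilters of a ground model.
Requirement $(\aleph)$ will come from the extender based Prikry forcing with interleaved collapses of Gitik and Magidor \cite{GM}; see \cite[Section 4]{Gi}.
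We quote the properties of this forcing that we need.

\begin{theorem}[Gitik--Magidor]\label{thmgm}
Let $V_1$ be a model of GCH in which $\kappa$ is $(\kappa+4)$-strong.
There is a generic extension $W$ of $V_1$, by a forcing of size $\kappa^{+4}$, with an increasing sequence $\langle\kappa_n:n<\omega\rangle$ cofinal in $\kappa$ such that:
\begin{enumerate}
\item[$(a)$] For some normal measure on $\kappa$ in $V_1$, every set of measure one contains almost all the $\kappa_n$.
\item[$(b)$] In $W$ we have $\kappa=\aleph_\omega$, GCH holds below $\kappa$ and $2^\kappa=\kappa^{+4}$. The cardinals $\kappa_n^{+i}$ for $i\leq5$, and all the cardinals above $\kappa$, are preserved.
\item[$(c)$] $W$ contains $V_1$-generic filters $C_n$, each extending the previous one, for
\[
\mathbb{C}_n=\Col(\omega,{<}\kappa_0)\times\prod_{k<n}\Col(\kappa_k^{+5},{<}\kappa_{k+1}).
\]
Every bounded subset of $\kappa$ in $W$ belongs to some $V_1[C_n]$.
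\item[$(d)$] In $W$ we have $\tcf(\prod_n\kappa_n^{+i},J^{\rm bd}_\omega)=\kappa^{+i}$ for $1\leq i\leq4$.
\end{enumerate}
\end{theorem}

The scale in $(d)$ consists of the generic sequences $t_\alpha$ attached to the coordinates $\alpha<\kappa^{+i}$ of the extender.
See \cite[Section 4]{Me} for this analysis without collapses, and compare \cite{GGS}.
Let us recall why the collapses do not affect it.
Suppose that $\dot f$ names an element of the product.
Once the stem reaches $\kappa_n$, the direct extensions which fix the $\mathbb{C}_n$-part form a $\kappa_n^{+5}$-closed order.
Since $|\mathbb{C}_n|=\kappa_n$, the Prikry property gives such an extension which bounds $\dot f(n)$ below $\kappa_n^{+i}$.
The usual diagonalization over stems yields a condition with maximal coordinate $\beta$, and a function $g\in V_1$, such that $\dot f(n)<g(t_\beta(n))<\kappa_n^{+i}$ is forced for almost all $n$.
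Then $t_\alpha$ dominates $\dot f$ whenever $j(g)(\beta)<\alpha<\kappa^{+i}$, where $j$ is the extender embedding.

For the rest of this section, $V$ satisfies GCH and $j:V\rightarrow M$ witnesses that $\kappa$ is huge.
Let $\Lambda$ be the set of cardinals which are strongly compact in $V_\kappa$.
For $\theta<j(\kappa)$, the measure on $[\theta]^{<\kappa}$ derived from $j$ belongs to $M$.
Hence $\kappa\in j(\Lambda)$, so $\Lambda$ is unbounded in $\kappa$.

Given $\lambda\in\Lambda$, call an ordinal $\rho$ \emph{$\lambda$-stable} if $j_U(\rho)=\rho$ for every $\lambda$-complete ultrafilter $U\in V_\kappa$.
Here $j_U$ is the ultrapower embedding, and stability is always computed in $V$.
A $\lambda$-stable ordinal is $\lambda'$-stable for every $\lambda'\in\Lambda$ above $\lambda$.
The next lemma adapts Kunen's proof \cite{Ku} that an ordinal is moved by only finitely many measurable cardinals; see also \cite{Sh938}.

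\begin{lemma}\label{lemstable}
In $V$ the following hold.
\begin{enumerate}
\item[$(a)$] Let $\lambda\in\Lambda$ and let $U\in V_\lambda$ be a countably complete ultrafilter on $Z$. If $f$ is a function on $Z$ whose values are $\lambda$-stable, then $[f]_U$ is $\lambda$-stable.
\item[$(b)$] Every ordinal is $\lambda$-stable for some $\lambda\in\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $(a)$, let $U'\in V_\kappa$ be $\lambda$-complete, with embedding $j_{U'}:V\rightarrow N$.
This embedding fixes every element of $V_\lambda$ and every value of $f$, so it fixes $U$ and $f$.
The model $N$ contains all the functions from $Z$ into the ordinals.
Hence $j_{U'}([f]_U)=([f]_U)^N=[f]_U$.

For $(b)$, let $\rho$ be the least counterexample.
Some countably complete $U\in V_\kappa$ satisfies $j_U(\rho)>\rho$, so $\rho=[f]_U$ for a function $f$ with values below $\rho$.
Since $\kappa$ is inaccessible, there is $\lambda\in\Lambda$ such that $U\in V_\lambda$ and all the values of $f$ are $\lambda$-stable.
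By $(a)$, $\rho$ is $\lambda$-stable, a contradiction.
\end{proof}

We now describe the model.
For $\xi\leq\kappa$ let $\xi^\dagger$ be the least element of $j(\Lambda)$ above $\xi$.
It is inaccessible, and it belongs to $\Lambda$ if $\xi<\kappa$.
Let $E$ be the set of Mahlo cardinals $\xi\leq\kappa$ which are limit points of $\Lambda$.
Let $\mathbb{P}$ be the Easton support iteration of length $\kappa+1$ which forces with $\Col(\xi^{+3},\xi^\dagger)$ at every $\xi\in E$, and is trivial elsewhere.
Let $G\subseteq\mathbb{P}$ be generic and put $V_1=V[G]$.

If $\xi\in E$ then the part of $\mathbb{P}$ below $\xi$ has size at most $\xi$, and the remainder is $\xi^{+3}$-closed.
So $\xi^+,\xi^{++},\xi^{+3}$ are preserved, and $|\xi^\dagger|=\xi^{+3}$ in $V_1$.
The usual count of names shows that $V_1$ satisfies GCH.

Silver's lifting argument (see \cite{Cu}) shows that $\kappa$ is $\kappa^{+5}$-supercompact in $V_1$.
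Indeed, $j(\mathbb{P})$ begins with $\mathbb{P}$, and in $V_1$ the remainder is closed up to the next inaccessible above $\kappa^\dagger$.
The generic for the last collapse has size $|\kappa^\dagger|<j(\kappa)$, so the union of its pointwise image is a master condition.
Thus $j$ lifts in an extension by the remainder.
By closure, the derived measure on $[\kappa^{+5}]^{<\kappa}$ belongs to $V_1$.

In particular $\kappa$ is $(\kappa+4)$-strong in $V_1$.
Let $W$ be given by Theorem \ref{thmgm}, and notice that $(\kappa^+)^V=\aleph_{\omega+1}^W$.
The set $E\cap\kappa$ belongs to every normal measure of $V_1$, so $\kappa_n\in E$ for almost all $n$.
The following claim bounds the ranks of $W$ by ultrapowers of $V$.

\begin{claim}\label{clmtransfer}
Suppose that $\kappa_n\in E$, $\lambda\in\Lambda\cap\kappa_n$ and $\sigma=|\lambda|^W$.
Then in $V$ there is a $\lambda$-complete ultrafilter $U\in V_{\kappa_n^\dagger}$ such that $\|\gamma\|^W_{\sigma,n}\leq j_U(\gamma)$ for every $\gamma<\kappa^+$.
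\end{claim}

\begin{proof}
Let $\theta=\kappa_n^{++}$ and $N=V[G\rest\kappa_n][C_n]$.
The poset $\mathbb{C}_n$ belongs to $V[G\rest\kappa_n]$ by the closure of the remainder of $\mathbb{P}$.
So $N$ is an extension of $V$ by a forcing of size $\kappa_n$.
We first observe:
\begin{enumerate}
\item[$(**)$] Every function in $W$ from $\theta$ into an ordinal below $\kappa$ belongs to $N$.
\end{enumerate}
Indeed, such a function belongs to $V_1[C_k]$ for some $k\geq n$.
The poset $\mathbb{C}_k$ is the product of $\mathbb{C}_n$ and a $\theta^+$-closed poset, so by Easton's lemma the function belongs to $V_1[C_n]$.
A second application of Easton's lemma, to $\mathbb{C}_n$ and the remainder of $\mathbb{P}$ over $V[G\rest\kappa_n]$, puts it in $N$.

In $W$ the set $[\theta]^{\leq\sigma}$ has size $\theta$, so we can copy $F_{\sigma,n}$ to a filter $F$ on $\theta$.
This filter has a base of size $\theta$, hence $F\in N$ by $(**)$.
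Fix $\gamma<\kappa^+$ and an injection $e:\gamma+1\rightarrow\kappa$ in $V$.

We claim that $\|f\|^W_{F+A}\leq\|f\|^N_{F+A}$ for every $f:\theta\rightarrow\gamma+1$ in $N$ and every $F$-positive $A$.
The proof is by induction on the right hand side.
Suppose that $g\in W$ and $g<_{F+A}f$; we may assume that $g:\theta\rightarrow\gamma+1$.
Let $A_k$ be the set of $z\in A$ for which $k$ is least with $e(g(z))<\kappa_k$.
By $(**)$, the sequence $\langle A_k:k<\omega\rangle$ belongs to $N$, and so does each $g\rest A_k$.
Apply $(*)$ in $N$ to find a positive $A_k$ with $\|f\|^N_{F+A_k}=\|f\|^N_{F+A}$.
Let $g'$ be equal to $g$ on $A_k$ and to zero elsewhere.
By the induction hypothesis,
\[
\|g\|^W_{F+A}\leq\|g'\|^W_{F+A_k}\leq\|g'\|^N_{F+A_k}<\|f\|^N_{F+A}.
\]
This completes the induction, so it suffices to bound $\beta=\|\gamma\|^N_F$.

In $V$, let $U$ be a fine $\lambda$-complete ultrafilter on $[\theta^+]^{<\lambda}$.
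It belongs to $V_{\kappa_n^\dagger}$ and does not depend on $\gamma$.
Let $T$ be the tree of finite decreasing sequences of ordinals below $\beta$, so the root of $T$ has rank $\beta$.
In $N$ choose functions $f_t$ for $t\in T$ as follows.
Let $f_\varnothing$ be constantly $\gamma$.
For $t=s^\frown\langle\xi\rangle$ choose $f_t<_Ff_s$ with $\|f_t\|^N_F\geq\xi$, and let $B_t=\{z:f_t(z)<f_s(z)\}\in F$.

In $V$ there are only $\theta^+$ nice names for subsets of $\theta$ in the forcing which gives $N$.
From a name for the sequence of the sets $B_t$ we therefore obtain a function $\pi:T-\{\varnothing\}\rightarrow\theta^+$ in $V$, such that $\pi(s)=\pi(t)$ implies $B_s=B_t$.

For $a\in([\theta^+]^{<\lambda})^V$, let $T_a$ consist of those $t\in T$ all of whose nonempty initial segments are mapped by $\pi$ into $a$.
In $W$ there are at most $\sigma$ different sets $B_t$ with $t\in T_a$, so they have a common point $z$.
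The function $t\mapsto f_t(z)$ strictly decreases along $T_a$.
Hence the root of $T_a$ has rank at most $\gamma$, and by absoluteness this is true in $V$.

Finally, work in $V$.
Every $t\in T$ belongs to $T_a$ for $U$-almost every $a$.
So $t\mapsto[a\mapsto\rk_{T_a}(t)]_U$ is defined on $T$ and strictly decreases along $T$.
Its value at the root is at most $j_U(\gamma)$, whence $\beta\leq j_U(\gamma)$.
\end{proof}

\begin{theorem}\label{thmgauge}
In $W$ there is a gauge on $\aleph_\omega$.
\end{theorem}

\begin{proof}
Requirement $(\aleph)$ follows from Theorem \ref{thmgm}$(d)$.
For $\rho<\kappa^+$, let $\lambda(\rho)$ be the least $\lambda\in\Lambda$ such that $\rho$ is $\lambda$-stable, and let $\sigma(\rho)=|\lambda(\rho)|^W$.

Fix $\gamma\leq\rho<\kappa^+$.
For almost all $n$ we have $\kappa_n\in E$ and $\lambda(\gamma),\lambda(\rho)<\kappa_n$.
Given such an $n$, take $U$ from Claim \ref{clmtransfer} with $\lambda=\lambda(\rho)$.
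Then $\|\rho\|_{\sigma(\rho),n}\leq j_U(\rho)=\rho$, which proves $(\beth)$.

If $\gamma<\rho$, put $\beta=j_U(\gamma)$.
Then $\|\gamma\|_{\sigma(\rho),n}\leq\beta<j_U(\rho)=\rho$.
The ordinal $\gamma$ is $\kappa_n^\dagger$-stable, hence so is $\beta$ by Lemma \ref{lemstable}$(a)$.
Therefore $\sigma(\beta)\leq|\kappa_n^\dagger|^W=\kappa_n^{+3}$, which proves $(\gimel)$.
\end{proof}

\section{Ordinal partition relations}

Until the proof of Theorem \ref{thmmain} we fix a cardinal $\mu$ with a gauge.
We begin by representing each indecomposable ordinal below $\mu^+$ as an iterated sum which is adapted to the gauge.
For $1<\rho<\mu^+$ choose a sequence $\langle\rho_\zeta:\zeta<\tau_\rho\rangle$ of nonzero ordinals below $\rho$, according to three cases.
\begin{enumerate}
\item[(I)] If $\rho$ is a successor, then $\tau_\rho=\omega$ and every $\rho_\zeta$ is the predecessor of $\rho$.
\item[(II)] If $\cf(\rho)>\omega$, then $\tau_\rho=\cf(\rho)$, the sequence is strictly increasing and cofinal in $\rho$, and $\sup_\zeta\sigma(\rho_\zeta)<\mu$. This is possible since $\cf(\mu)=\omega$.
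\item[(III)] If $\cf(\rho)=\omega$, then $\tau_\rho=\omega$. Using $(\gimel)$, we choose the $\rho_k$ together with nonzero ordinals $\gamma_k$ cofinal in $\rho$ and increasing integers $n_k$, so that $\sigma(\rho)\leq\kappa_{n_0}$ and
\[
\gamma_k\leq\|\gamma_k\|_{\sigma(\rho),n_k}\leq\rho_k<\gamma_{k+1},\qquad\sigma(\rho_k)\leq\kappa_{n_k}^{+3}.
\]
\end{enumerate}

Let $A_1$ be a singleton, and let $A_\rho=\bigcup_{\zeta<\tau_\rho}\{\zeta\}\times A_{\rho_\zeta}$, ordered lexicographically.
The \emph{sections} of $X\subseteq A_\rho$ are the sets $X_\zeta=\{x:(\zeta,x)\in X\}\subseteq A_{\rho_\zeta}$.
Sections of partial functions on $A_\rho$ are defined in the same way.

Put $0^*=0$, and $\gamma^*=\gamma+1$ for $\gamma>0$.
We define the \emph{weight} of $X\subseteq A_\rho$ by recursion on $\rho$.
If $\rho=1$ then $w(X)=|X|$.
Otherwise,
\[
w(X)=
\begin{cases}
\min_{k<\omega}\sup_{k\leq n<\omega}w(X_n)^*&\text{if }\tau_\rho=\omega,\\
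\sup_{\zeta<\tau_\rho}w(X_\zeta)&\text{if }\tau_\rho>\omega.
\end{cases}
\]
Weight is monotone with respect to inclusion.
To compare it with order type, let $o(0)=0$ and $o(1+\gamma)=\omega^\gamma$ (ordinal exponentiation).
The function $o$ is continuous, and $o(\delta+1)=o(\delta)\cdot\omega$ for $\delta\geq1$.

\begin{lemma}\label{lemweight}
Suppose that $1\leq\rho<\mu^+$ and $X\subseteq A_\rho$.
\begin{enumerate}
\item[$(a)$] $w(A_\rho)=\rho$ and $\otp(A_\rho)=o(\rho)$.
\item[$(b)$] $\otp(X)\geq o(w(X))$.
\item[$(c)$] Let $F$ be a countably complete filter on $Z$, and let $X^z\subseteq A_\rho$ for $z\in Z$. Assume that $\{z:x\in X^z\}\in F$ for every $x\in X$. Then $w(X)\leq\|f\|_F$, where $f(z)=w(X^z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
All parts are proved by induction on $\rho$, and they are clear for $\rho=1$.
Part $(a)$ follows from the definitions, once we note that for a limit $\rho$ one has $\sum_{\xi<\zeta}o(\rho_\xi)\leq o(\rho_\zeta)$, by induction on $\zeta$.

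For $(b)$ we may assume that $w(X)>0$.
If $\tau_\rho>\omega$, or if $w(X)$ is a limit ordinal, then $w(X)\leq\sup_\zeta w(X_\zeta)$ and we use the continuity of $o$.
In the remaining case $\tau_\rho=\omega$ and $w(X)=\delta+1$.
Here $\delta\geq1$, since $\gamma^*$ is never $1$.
Infinitely many sections have weight at least $\delta$, so $\otp(X)\geq o(\delta)\cdot\omega=o(\delta+1)$.

We prove $(c)$ for all filters simultaneously.
Let $f_\zeta(z)=w((X^z)_\zeta)$.
If $\tau_\rho>\omega$ then $\|f\|_F\geq\|f_\zeta\|_F\geq w(X_\zeta)$ for every $\zeta$, as required.

Suppose that $\tau_\rho=\omega$, and let $Z_k=\{z:f(z)=\sup_{n\geq k}f_n(z)^*\}$.
These sets cover $Z$, so by $(*)$ there is $k$ such that $F'=F+Z_k$ is proper and $\|f\|_{F'}=\|f\|_F$.
Let $n\geq k$ be such that $w(X_n)>0$.
By the induction hypothesis $\|f_n\|_{F'}\geq w(X_n)>0$.
So $f_n$ is positive $F'$-almost everywhere, and hence $f_n<_{F'}f$.
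It follows that $\|f\|_{F'}\geq w(X_n)+1$.
Thus $\|f\|_F\geq\sup_{n\geq k}w(X_n)^*\geq w(X)$.
\end{proof}

The next lemma reduces the number of patterns, at a cost in weight which is measured by the rank.

\begin{lemma}\label{lemcompress}
Suppose that $X\subseteq A_\rho$, $\aleph_0\leq\sigma\leq\kappa_n$ and $w(X)\geq\|\gamma\|_{\sigma,n}$.
Let $\mathcal{C}$ be a set of at most $\kappa_n^+$ partial functions from $A_\rho$ into $m$.
Then there are $X'\subseteq X$ and $\mathcal{C}'\subseteq\mathcal{C}$ such that $w(X')\geq\gamma$, $|\mathcal{C}'|\leq2^\sigma$, and for every $h\in\mathcal{C}$ there is $h'\in\mathcal{C}'$ with $h\rest X'=h'\rest X'$.
\end{lemma}

\begin{proof}
Call two points of $X$ equivalent if each $h\in\mathcal{C}$ is undefined at both or takes the same value at both.
There are at most $2^{\kappa_n^+}=\kappa_n^{++}$ classes.
List them as $\langle P_\xi:\xi<\kappa_n^{++}\rangle$, allowing empty entries.
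For $z\in[\kappa_n^{++}]^{\leq\sigma}$ let $X^z=\bigcup_{\xi\in z}P_\xi$.

If $w(X^z)<\gamma$ for every $z$, then Lemma \ref{lemweight}$(c)$ gives $w(X)<\|\gamma\|_{\sigma,n}$, contrary to our assumption.
So some $X'=X^z$ has weight at least $\gamma$.
The members of $\mathcal{C}$ have at most $(m+1)^\sigma=2^\sigma$ restrictions to $X'$.
Let $\mathcal{C}'$ contain one function for each restriction.
\end{proof}

Call $D\subseteq A_\rho$ \emph{full} if $w(X\cap D)=w(X)$ for every $X\subseteq A_\rho$.
If all the sections of $D$ are full then $D$ is full.
When $\tau_\rho=\omega$, it is enough that almost all the sections are full.

\begin{definition}[Code]
Let $\mathcal{G}$ be a family of functions from $A_\rho$ into $m$.
A \emph{code} for $\mathcal{G}$ is a pair $(X,\mathcal{C})$ such that:
\begin{enumerate}
\item[$(a)$] $X\subseteq A_\rho$ and $w(X)=\rho$.
\item[$(b)$] $\mathcal{C}$ is a set of functions into $m$ whose domains are full subsets of $A_\rho$.
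\item[$(c)$] Every $g\in\mathcal{G}$ agrees with some $h\in\mathcal{C}$ on $X\cap\dom(h)$.
\end{enumerate}
The \emph{size} of the code is $|\mathcal{C}|$.
\end{definition}

\begin{claim}\label{clmcode}
If $1\leq\rho<\mu^+$, then every family $\mathcal{G}$ of at most $\mu^+$ functions from $A_\rho$ into $m$ has a code of size at most $2^{\sigma(\rho)}$.
\end{claim}

\begin{proof}
We use induction on $\rho$, the case $\rho=1$ being trivial.
For $\zeta<\tau_\rho$, let $(X_\zeta,\mathcal{C}_\zeta)$ be a code of size at most $2^{\sigma(\rho_\zeta)}$ for the family of sections $\{g_\zeta:g\in\mathcal{G}\}$.

In cases (I) and (II), let $X$ be the set with sections $X_\zeta$.
Let $\mathcal{C}$ consist of all the functions $h$ such that $h_\zeta\in\mathcal{C}_\zeta$ for every $\zeta$.
Then $(X,\mathcal{C})$ is a code for $\mathcal{G}$.
Its size is less than $\mu$, since $\tau_\rho<\mu$, the cardinals $\sigma(\rho_\zeta)$ are bounded below $\mu$, and $\mu$ is a strong limit.
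By $(\beth)$ there is $n$ such that $|\mathcal{C}|,\sigma(\rho)\leq\kappa_n$ and $\|\rho\|_{\sigma(\rho),n}=\rho$.
Lemma \ref{lemcompress}, with $\gamma=\rho$ and $\sigma=\sigma(\rho)$, gives the required code.

In case (III) the same product might have size $\mu^{\aleph_0}$, and here we use $(\aleph)$.
For $g\in\mathcal{G}$ and $k<\omega$, choose $h_{g,k}\in\mathcal{C}_k$ which agrees with $g_k$ on $X_k\cap\dom(h_{g,k})$.
By the choice of $\rho_k$ we have $|\mathcal{C}_k|\leq\kappa_{n_k}^{+4}$.
Fix an injection of $\mathcal{C}_k$ into $\kappa_{n_k}^{+4}$, and let $f_g(k)$ be the image of $h_{g,k}$.
Requirement $(\aleph)$ passes to subsequences, so a single $f^*\in\prod_k\kappa_{n_k}^{+4}$ eventually dominates every $f_g$.

Retain only the members of $\mathcal{C}_k$ whose image is below $f^*(k)$.
At most $\kappa_{n_k}^{+3}$ members remain, and for each $g$ the function $h_{g,k}$ is retained for almost all $k$.
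Repeat this argument in $\prod_k\kappa_{n_k}^{+3}$ and then in $\prod_k\kappa_{n_k}^{++}$, setting $f_g(k)=0$ if $h_{g,k}$ was already discarded.
We arrive at sets $\mathcal{C}'_k\subseteq\mathcal{C}_k$ of size at most $\kappa_{n_k}^+$, such that every $g\in\mathcal{G}$ satisfies $h_{g,k}\in\mathcal{C}'_k$ for almost all $k$.

Now $w(X_k)=\rho_k\geq\|\gamma_k\|_{\sigma(\rho),n_k}$, so Lemma \ref{lemcompress} applies to $X_k$ and $\mathcal{C}'_k$.
It yields $X'_k\subseteq X_k$ of weight at least $\gamma_k$, and $\mathcal{C}''_k\subseteq\mathcal{C}'_k$ of size at most $2^{\sigma(\rho)}$, with the same restrictions to $X'_k$ as $\mathcal{C}'_k$.
Let $X$ be the set with sections $X'_k$.
Its weight is $\rho$, as the $\gamma_k$ are cofinal in $\rho$.

Let $\mathcal{C}$ consist of the functions $h$ such that, for some $k_0$, the section $h_k$ is empty for $k<k_0$ and belongs to $\mathcal{C}''_k$ for $k\geq k_0$.
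These functions have full domains, and every $g\in\mathcal{G}$ agrees with one of them, say $h$, on $X\cap\dom(h)$.
Finally, $|\mathcal{C}|\leq(2^{\sigma(\rho)})^{\aleph_0}=2^{\sigma(\rho)}$.
\end{proof}

\begin{corollary}\label{correap}
For every indecomposable $\alpha<\mu^+$ there is an infinite cardinal $\chi(\alpha)<\mu$ with the following property.
Given at most $\mu^+$ functions from $\alpha$ into $m$, there is a family of at most $\chi(\alpha)$ subsets of $\alpha$, each of type $\alpha$, such that every given function is constant on one of them.
In particular, $\binom{\mu^+}{\alpha}\rightarrow\binom{\mu^+}{\alpha}_m$.
\end{corollary}

\begin{proof}
Let $\alpha=o(\rho)$, identify $\alpha$ with $A_\rho$, and put $\chi(\alpha)=2^{\sigma(\rho)}$.
Take a code $(X,\mathcal{C})$ from Claim \ref{clmcode}.
For $h\in\mathcal{C}$ the set $X\cap\dom(h)$ has weight $\rho$, so it has type $\alpha$ by Lemma \ref{lemweight}.
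As $\alpha$ is indecomposable, $h$ is constant on a subset of $X\cap\dom(h)$ of type $\alpha$.
Choose one such subset for each $h$.
\end{proof}

We turn to a coloring $c:[\mu^+]^2\rightarrow m$.
Define families $\mathcal{L}_\varepsilon$ of subsets of $\mu^+$ by recursion on the ordinal $\varepsilon$.
The family $\mathcal{L}_0$ consists of the sets with at most one element.
For $\varepsilon>0$, a set belongs to $\mathcal{L}_\varepsilon$ if it is the union of a sequence of \emph{layers} from $\bigcup_{\varepsilon'<\varepsilon}\mathcal{L}_{\varepsilon'}$, each lying entirely below the later ones, such that all the pairs which meet two different layers have the same color.
A set is \emph{layered} if it belongs to some $\mathcal{L}_\varepsilon$.
By induction, each $\mathcal{L}_\varepsilon$ is closed under subsets.

\begin{lemma}\label{lemlayered}
If $\alpha<\mu^+$ is indecomposable, then every $S\subseteq\mu^+$ of size $\mu^+$ has a layered subset of type $\alpha$.
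\end{lemma}

\begin{proof}
We use induction on $\alpha$, the case $\alpha=1$ being trivial.
Let $\tau=\cf(\alpha)<\mu$.
Choose indecomposable ordinals $\alpha_\zeta<\alpha$ for $\zeta<\tau$, so that every cofinal subsequence has sum $\alpha$.
If $\tau>\omega$ we may assume, by passing to a subsequence, that the cardinals $\chi(\alpha_\zeta)$ are bounded below $\mu$.
In any case, the tree $T=\bigcup_{\zeta<\tau}\prod_{\xi<\zeta}\chi(\alpha_\xi)$ has size at most $\mu$.

We define sets $S_s\subseteq S$ for $s\in T$, starting from $S_\varnothing=S$ and taking intersections at limit levels.
Let $s$ have length $\zeta$.
If $|S_s|\leq\mu$, let every $S_{s^\frown k}$ be empty.
Otherwise, choose a layered set $B_s\subseteq S_s$ of type $\alpha_\zeta$.
Apply Corollary \ref{correap} to the functions $x\mapsto c(\{x,y\})$ on $B_s$, for $y\in S_s$ above $\sup B_s$.
This divides these ordinals $y$ into sets $S_{s^\frown k}$ for $k<\chi(\alpha_\zeta)$, some possibly empty.
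It also provides sets $B_{s,k}\subseteq B_s$ of type $\alpha_\zeta$ such that $c$ is constant on $B_{s,k}\times S_{s^\frown k}$.

Each difference $S_s-\bigcup_kS_{s^\frown k}$ has size at most $\mu$, so some $y\in S$ belongs to none of them.
This $y$ determines a branch $b$ of length $\tau$ with $y\in S_{b\rest\zeta}$ for all $\zeta<\tau$.
Let $X_\zeta=B_{b\rest\zeta,b(\zeta)}$, a layered set of type $\alpha_\zeta$.
If $\zeta<\xi$ then $X_\xi\subseteq S_{b\rest(\zeta+1)}$.
So $X_\xi$ lies above $X_\zeta$, and $c$ is constant on $X_\zeta\times X_\xi$ with a value $i_\zeta$ which does not depend on $\xi$.
Some color $i$ is equal to $i_\zeta$ for cofinally many $\zeta$.
The union of the corresponding sets $X_\zeta$ is layered and has type $\alpha$.
\end{proof}

It remains to find homogeneous sets inside layered ones.
In the next lemma and its application, powers of $\mu$ are ordinal powers.

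\begin{lemma}\label{lemhom}
Suppose that $\alpha_0,\dots,\alpha_{m-1}<\mu^+$, and let $\rho=\alpha_0\oplus\dots\oplus\alpha_{m-1}$.
Every layered set of type at least $\mu^{\rho+1}$ contains, for some $i<m$, a homogeneous set of color $i$ and type $\alpha_i$.
\end{lemma}

\begin{proof}
Let $A$ be a counterexample with $\rho$ minimal.
Then every $\alpha_i$ is at least $2$.
Since $\mu$ is singular, there is an infinite regular $\lambda<\mu$ such that each $\alpha_i$ is a sum of fewer than $\lambda$ ordinals smaller than $\alpha_i$.
Let $\delta=\mu^\rho\cdot\lambda$.
This ordinal has cofinality $\lambda$, and its nonempty final segments have type $\delta$.

Choose $X\subseteq A$ of type $\delta$ which belongs to $\mathcal{L}_\varepsilon$ for the least possible $\varepsilon$.
Fix its layers, and let $i$ be the color between them.
By the minimality of $\varepsilon$, every layer has type less than $\delta$.
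Layers are convex in $X$, so each one is bounded in $X$.

Write $\alpha_i=\sum_{\xi<\nu}\beta_\xi$, where $\nu<\lambda$ and $\beta_\xi<\alpha_i$.
By recursion we choose bounded sets $H_\xi\subseteq X$, homogeneous of color $i$ and type $\beta_\xi$.
At stage $\xi$ the union of the earlier sets is bounded in $X$.
Hence some nonempty final segment of $X$ lies above all the layers which meet this union.
Let $Y$ consist of the first $\mu^\rho$ elements of that segment, so $Y$ is layered and bounded in $X$.

Replacing $\alpha_i$ by $\beta_\xi$ gives a natural sum $\rho'<\rho$, and $\mu^{\rho'+1}\leq\otp(Y)$.
By the minimality of $\rho$, the lemma applies to $Y$ with these ordinals.
For $\ell\neq i$, the set $A$ has no homogeneous subset of color $\ell$ and type $\alpha_\ell$.
So $Y$ contains the required $H_\xi$.

Different sets $H_\xi$ meet different layers.
Therefore $\bigcup_{\xi<\nu}H_\xi$ is homogeneous of color $i$ and type $\alpha_i$, contradicting the choice of $A$.
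\end{proof}

\begin{theorem}\label{thmrelation}
If there is a gauge on $\mu$, then $\mu^+\rightarrow(\alpha)^2_m$ for every $\alpha<\mu^+$ and every finite $m$.
\end{theorem}

\begin{proof}
Let $\rho$ be the natural sum of $m$ copies of $\alpha$.
The ordinal $\mu^{\rho+1}$ is indecomposable and smaller than $\mu^+$.
Given a coloring, Lemma \ref{lemlayered} provides a layered set of this type.
By Lemma \ref{lemhom}, it has a homogeneous subset of type $\alpha$.
\end{proof}

The last step is the collapse of $2^\mu$, which is used in \cite{GV} for the same purpose.

\begin{proof}[Proof of Theorem \ref{thmmain}]
Work in the model $W$ of Section 2, with $\mu=\aleph_\omega$.
The required relation holds there by Theorems \ref{thmgauge} and \ref{thmrelation}.
Moreover, $2^\mu=\mu^{+4}$, and GCH holds below $\mu$ and from $\mu^{+4}$ onward.
So the $\mu^+$-closed poset $\Col(\mu^+,\mu^{+4})$, which has size $\mu^{+4}$, forces GCH.

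Let $\alpha<\mu^+$, and suppose that $p$ forces $\dot c:[\mu^+]^2\rightarrow m$.
Choose a decreasing sequence $\langle p_\delta:\delta<\mu^+\rangle$ below $p$, such that $p_\delta$ decides $\dot c\rest[\delta]^2$.
These decisions form a coloring in $W$, which has a homogeneous set $H$ of type $\alpha$.
There is $\delta<\mu^+$ with $H\subseteq\delta$, and $p_\delta$ forces that $H$ is homogeneous for $\dot c$.
\end{proof}

Let us verify that the relation is optimal.
The order type cannot be raised, since $\aleph_{\omega+1}\nrightarrow(\aleph_{\omega+1})^2_2$ by Sierpi\'nski's coloring.
As for the number of colors, fix injections $e_y:y\rightarrow\aleph_\omega$ for $y<\aleph_{\omega+1}$, and color $x<y$ by the least $n$ such that $e_y(x)<\aleph_n$.
Each element of a homogeneous set has fewer than $\aleph_\omega$ predecessors in that set, so $\aleph_{\omega+1}\nrightarrow(\aleph_\omega+1)^2_\omega$.

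A gauge on $\mu$ implies $2^\mu>\mu^+$, so our method needs large cardinals.
We do not know whether the relation itself needs them.

\begin{question}
Is it consistent with GCH that $\aleph_{\omega+1}\nrightarrow(\alpha)^2_2$ for some $\alpha<\aleph_{\omega+1}$?
In particular, does this happen in $L$?
\end{question}

\end{document}
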